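# An exponential quantum speedup for low-rank linear regression in small space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum algorithms for low-rank linear regression use logarithmically many qubits, whereas their "quantum-inspired" classical counterparts store a large sketch of the input. We prove that the sketch is unavoidable.

Consider sampling from $A^+b$ given length-squared sample and query access to $A\in\mathbb R^{n\times n}$, where $\|A\|_{\mathrm F}\|A^+\|\le K$ and $\|A\|\|A^+\|\le\kappa$. A quantum computer does this in $\mathrm{poly}(K,\log n)$ time on $O(\log n)$ qubits. We show that every classical algorithm with $O(\log n)$ bits of memory needs $n^{0.3}$ oracle calls, even when $K=\mathrm{polylog}(n)$. With as many as $K^{2-\delta}$ bits, it still needs $K^{\Omega(\log\kappa)}$ calls. The second bound is sharp in both resources: we give a $K^{O(\log\kappa)}$-time algorithm that stores $O(\log\kappa)$ numbers, and $O(K^2)$ numbers are known to suffice for polynomial time. Without a memory bound, the speedup for this problem is polynomial, and only quartic at fixed $\kappa$. The lower bounds are unconditional and hold for a decision problem that a quantum computer solves from copies of the data state alone.

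## 1 Introduction

Dequantization is the main reason to doubt that quantum linear algebra gives large speedups on low-rank data. With coherent access to $A$, a quantum computer samples from the solution of a linear system in time polynomial in $K=\|A\|_{\mathrm F}\|A^+\|$ and polylogarithmic in the dimension [HHL09, CGJ19]. With length-squared sampling access, a classical computer does the same with polynomial overhead [Tan19, CGL+20]. Gilyén, Song and Tang [GST22] lowered the exponent of this overhead to 12 and highlighted the question of whether any large speedup survives. At fixed condition number the exponent is now known to be exactly 4 [SM22, BT24, CKR+25, CHKO26].

These comparisons count only time. The quantum algorithm also uses very little space, since it holds its vector in $O(\log n)$ qubits. The classical algorithms hold theirs as a combination of at least about $K^2$ sampled rows. We ask whether low-rank regression can be dequantized in time and space together.

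It cannot. Among algorithms with logarithmic memory, the quantum speedup is exponential, in the same regime $K=\mathrm{polylog}(n)$ in which it was first proposed and then dequantized. It remains superpolynomial until the classical algorithm has room for essentially the whole sketch.

### 1.1 Our model

We use the standard oracles of the quantum-inspired literature.

**Definition 1.1 (sample and query access).** The oracle $\mathrm{SQ}(A)$ can

- sample a row $i$ with probability $\|A_{i,*}\|^2/\|A\|_{\mathrm F}^2$;
- given a nonzero row $i$, sample a column $j$ with probability $A_{i,j}^2/\|A_{i,*}\|^2$;
- return any entry, any row norm, or $\|A\|_{\mathrm F}$.

Each sample uses fresh randomness internal to the oracle. For a vector $b$, $\mathrm{SQ}(b)$ treats $b$ as a single row.

**Definition 1.2 (memory).** An algorithm with $S$ *bits* keeps a state in $\{0,1\}^S$ between oracle calls. Each call is an arbitrary measurable function of the state, the step number and a random seed. The next state is such a function of these and the reply. The output is a function of the final state and the seed.

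The program, the clock, the seed and all computation within a step are free. The data behind the oracle is not charged to either the classical or the quantum algorithm.

**Notations.** Logarithms are base 2, and $A^+$ is the pseudoinverse. For a subspace or tuple of vectors $W$ in $\mathbb R^k$, $\mathrm{Stab}(W)\subseteq SO(k)$ is its pointwise stabilizer. The *cosine* of two subspaces is the largest inner product between their unit vectors, or zero if either is trivial. For measures, $P\approx_\eta P'$ means $e^{-\eta}P'\le P\le e^{\eta}P'$.

### 1.2 Our results

**Problem $\mathrm{Reg}(K,\kappa)$.** Let $2\le\kappa\le K$. We are given $\mathrm{SQ}(A)$, $\mathrm{SQ}(A^{\mathsf T})$, $\mathrm{SQ}(b)$ and $\|A\|$, where $b\ne0$ lies in the range of $A\in\mathbb R^{n\times n}$ and
$$\|A\|_{\mathrm F}\|A^+\|\le K,\qquad \|A\|\|A^+\|\le\kappa .$$
For $x^*=A^+b$, output an index whose law is within total variation distance $1/5$ of $\big((x^*_j)^2/\|x^*\|^2\big)_j$.

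The output guarantee of [GST22] with $\varepsilon=0.05$ solves this problem, so our lower bounds apply to that guarantee too. On the quantum side, the data-structure block-encoding and pseudoinverse of [GSLW19, Lemma 50 and Theorem 41], followed by amplitude amplification, solve it with $\tilde O(\kappa K)$ calls and $O(\log n)$ qubits. Variable-time amplification lowers the calls to $\tilde O(K)$ [CGJ19].

**Theorem 1.3 (exponential separation in logarithmic space).** For every constant $C\ge1$ and all large $n$, there is $K\le(\log n)^{O(C)}$ with the following property. Every classical algorithm with $C\log n$ bits that solves $\mathrm{Reg}(K,K)$ in dimension $n$ makes at least $n^{0.3}$ calls.

**Theorem 1.4 (memory threshold).** For every $\delta\in(0,1)$ there are $c,\kappa_0>0$ such that the following holds for all $K\ge\kappa\ge\kappa_0$. Every classical algorithm with $K^{2-\delta}$ bits that solves $\mathrm{Reg}(K,\kappa)$ makes at least $K^{c\log\kappa}$ calls. This holds already in dimension $n=K^{O(\log\kappa)}$.

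In particular, below the threshold the speedup exceeds any given polynomial at a large enough *constant* condition number. The next result matches the exponent. As usual for upper bounds in this area, a *word* is an index or a scalar, and arithmetic has unit cost.

**Theorem 1.5 (small-space algorithm).** $\mathrm{Reg}(K,\kappa)$ can be solved classically in time $K^{O(\log\kappa)}$ with $O(\log\kappa)$ words.

The resulting picture is as follows.

| Classical memory | Oracle calls | Source |
|---|---|---|
| $O(\log n)$ bits | $n^{\Omega(1)}$, even for $K=\mathrm{polylog}(n)$ | Theorem 1.3 |
| $O(\log\kappa)$ words up to $K^{2-\delta}$ bits | $K^{\Theta(\log\kappa)}$ | Theorems 1.4 and 1.5 |
| $O(K^2)$ words | $\mathrm{poly}(K)$ | [CKR+25] |

The separation does not depend on giving the quantum algorithm a QRAM. The direct quantum analogue of a length-squared sample is a copy of $|A\rangle=\sum_{i,j}A_{i,j}|i,j\rangle/\|A\|_{\mathrm F}$, and such copies suffice.

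**Proposition 1.6.** The lower bounds of Theorems 1.3 and 1.4 hold for deciding whether one fixed coordinate of $x^*$ is zero or carries $4/5$ of $\|x^*\|^2$, with error probability at most $1/5$ and a fixed, known $b$. On the hard instances, a quantum algorithm decides this using $\mathrm{poly}(K)$ copies of $|A\rangle$ and $O(\log n)$ qubits.

**Challenges.** Our hard system copies a vector through a chain of layers, each written in its own random, highly redundant frame. The algorithm must find the sign with which the vector arrives. Four points need care.

- First, memory need not be a list of indices. We use it only to bound the *width*, which is the number of sampled indices that have been used and will be used again.
- Second, the algorithm is adaptive and can decide late which indices to reuse. We therefore compare the two signs multiplicatively, for every fixed pattern of queries.
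- Third, the sharp threshold requires a pointwise mixing bound for random rotations that fix subspaces of nearly full polynomial dimension. We obtain it from the representation theory of $SO(k)$.
- Fourth, errors add up over superpolynomially many time blocks. For Theorem 1.4 we offset this by squaring the error at each level of a recursion.

### 1.3 Discussion

**Comparisons to prior work.** Mande and Shao [MS25] proved lower bounds quadratic in $\|A\|_{\mathrm F}$. Chakrabarti, Herman, Kim and Ozgul [CHKO26] proved a nearly quartic bound for sampling, which is the best possible at fixed $\kappa$ without a memory restriction. Grønlund and Larsen [GL24] obtained an exponential separation for sparse systems. There $K$ is polynomial in the dimension, so dequantization does not apply.

Zhao et al. [ZZN+26] proved exponential space advantages for sparse problems presented as a stream of classical samples. Their quantum algorithm needs no quantum data, while ours does. On the other hand, their superpolynomial sample bound uses an input that changes over time. Our input is fixed and low-rank, and the classical algorithm may query any entry.

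**Comparison to [GST22].** At constant accuracy, that algorithm stores its iterate using about $K^2\kappa^2$ rows. Theorem 1.4 shows that for $\kappa=K^{o(1)}$ tending to infinity, no polynomial-time algorithm can do with polynomially less than $K^2$ memory, however it represents the iterate.

**Earlier techniques.** The recursion over time blocks is inspired by lower bounds for graph automata [BE98, EPA99]. Squaring errors by composition follows the idea of [MPR07], and comparing transcripts one at a time is Patarin's method [Pat08]. The bound on width is an ex post facto argument in the style of [DKW11]. The mixing proof uses the Fourier method of [DS81], which was applied to random rotations in [Ros94]. Theorem 1.5 combines Savitch's recursion [Sav70] with the rejection sampler of [Tan19].

**Outlook.** Our lower bounds concern the oracle of Definition 1.1, whose samples cannot be replayed. An algorithm that can inspect an explicit sampling tree can revisit a fixed sketch without storing it. We make no claim in that setting, and we do not expect Theorem 1.3 to hold there. Ruling out small-space polynomial-time algorithms for it runs into the open problem of simulating quantum logspace [TS13]. Proposition 1.6 shows that our quantum algorithm needs no replay either. The exact tradeoff between a constant number of words and $\log\kappa$ words remains open.

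## 2 Proofs

We first describe the hard instances. Fix integers $k,\ell\ge2$ and a sign $s\in\{\pm1\}$. Let $M$ be the matrix of the following system in $z_1,\dots,z_\ell\in\mathbb R^k$ and $y\in\mathbb R$:
$$z_1=e_1,\qquad z_i-z_{i-1}=0\quad(2\le i\le\ell),\qquad y/\sqrt\ell-s\langle e_1,z_\ell\rangle=1 .$$
The solution is $z_i=e_1$ and $y=(1+s)\sqrt\ell$. We have $\|M\|\le3$ and $\|M\|_{\mathrm F}^2\le2k\ell$, and forward substitution gives $\|M^{-1}\|\le3\ell$. Negating the last row and column flips $s$, so the singular values do not depend on $s$.

Now take $L=2\ell-1$ *layers*. Each has $qk$ *vertices* $v$, whose unit vectors $g_v\in\mathbb R^k$ form $q$ independent Haar-random orthonormal bases. The vertices of a layer receive distinct, uniformly random *labels* in $[N]$. Let $F_a\in\mathbb R^{N\times k}$ have row $g_v^{\mathsf T}/\sqrt q$ at the label of each vertex $v$ of layer $a$, and zeros elsewhere. Then $F_a^{\mathsf T}F_a=I$. Put
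$$A=\mathrm{diag}(I_k,F_2,F_4,\dots,F_{L-1},1)\;M\;\mathrm{diag}(F_1,F_3,\dots,F_L,1)^{\mathsf T}.$$
Call the last row and column *marked*, and pad with zeros to any size $n>\ell N$. Let $b$ be 1 in the first row and the marked row, and 0 elsewhere. The outer factors have orthonormal columns, so $b$ is in the range of $A$ and
$$\|A\|\|A^+\|\le9\ell,\qquad \|A\|_{\mathrm F}^2\|A^+\|^2\le18k\ell^3. \tag{1}$$
The marked coordinate of $x^*$ has sampling probability $4/5$ if $s=1$, and $0$ if $s=-1$.

Up to known factors, the unknown entries of $A$ are of three kinds: coordinates of $g_v$ in layer 1, inner products between adjacent layers, and $(Q_sg_u)_1$ in layer $L$, where $Q_s=\mathrm{diag}(s,s,1,\dots,1)$. This motivates the next definition.

**Definition 2.1 (schedule).** A *schedule* on $L$ layers is a fixed sequence of steps, each idle or a *query* at a *junction* $a\in\{0,\dots,L\}$. A query names a vertex $u$ of layer $a$ (if $a\ge1$) and a vertex $v$ of layer $a+1$ (if $a<L$). Given *frames* $R,R'\in SO(k)$, its answer is
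$$Rg_v\ \text{ if }a=0,\qquad R'g_u\ \text{ if }a=L,\qquad \langle g_u,g_v\rangle\ \text{ otherwise}.$$
A vertex is *active* from the first to the last step that names it. The *width* is the largest number of vertices active at one step.

A *cell* is the restriction of a schedule to an interval of layers and an interval of steps. It is itself a schedule, so at its two outer junctions it reports whole vectors.

Section 2.1 proves the mixing bound and Section 2.2 turns it into a statement about chains of vertices. Sections 2.3 and 2.4 show that schedules of small width reveal almost nothing about the right frame. Section 2.5 reduces algorithms to schedules.

Throughout, $\alpha\in(0,1)$ is fixed and $k$ is large in terms of $\alpha$. We use integers $m\ge300/\alpha$ and $r\le k^{1-\alpha}/2$, and we set $\varepsilon_0=(k/2)^{-\alpha m/64}$.

### 2.1 Products of random stabilizers

**Lemma 2.2.** Let $W_1,\dots,W_m\subseteq\mathbb R^k$ have dimension at most $k^{1-\alpha}$, and let consecutive ones have cosine at most $k^{-\alpha/2}$. Let $h_a\in\mathrm{Stab}(W_a)$ be independent and Haar-random. Then $h_m\cdots h_1$ has a density on $SO(k)$ that is everywhere within $k^{-\alpha m/64}$ of 1.

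*Proof.* Let $\rho$ be a nontrivial irreducible unitary representation of $SO(k)$, of dimension $d$. Let $\Pi_W$ be the orthogonal projector onto the vectors fixed by $\mathrm{Stab}(W)$, and write $\nu(\dim W)$ for its rank. The Fourier coefficient of the product at $\rho$ is $\Pi_{W_m}\cdots\Pi_{W_1}$. Put $r_0=\lfloor k^{1-\alpha}\rfloor$ and $t=\lceil36k^{1-\alpha}\rceil$.

*Step 1: comparison with a random subspace.* We claim that consecutive subspaces $W,W'$ satisfy
$$\|\Pi_{W'}\Pi_W\|^2\le2\nu(t)/d. \tag{2}$$
We may assume that both are nonzero. Let $V$ be a uniformly random $t$-dimensional subspace. Let $X,X',\tilde X$ be matrices whose columns are orthonormal bases of $W,W',V$. Put $C=X^{\mathsf T}X'$ and $G=X^{\mathsf T}\tilde X$.

We use the following bound [DS01, Theorem II.13]. For a standard Gaussian $a\times a'$ matrix with $a\ge a'$, each of the inequalities
$$\sigma_{\min}\ge\sqrt a-\sqrt{a'}-u,\qquad \sigma_{\max}\le\sqrt a+\sqrt{a'}+u \tag{3}$$
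fails with probability at most $e^{-u^2/2}$.

The singular values of $G$ are distributed as those of the top $t$ rows of $Y(Y^{\mathsf T}Y)^{-1/2}$, where $Y$ is a $k\times\dim W$ Gaussian matrix. So with probability at least $1/2$,
$$\sigma_{\min}(G)\ge\frac{\sqrt t-\sqrt{r_0}-2}{\sqrt k+\sqrt{r_0}+2}\ge k^{-\alpha/2}\ge\|C\| .$$
In that case $Z_1=G^+C$ is a contraction. Since $\dim\ker G\ge r_0$, we can choose $Z_0$ with $\dim W'$ orthonormal columns in $\ker G$. Then
$$X''=\tilde X\big(Z_1+Z_0(I-Z_1^{\mathsf T}Z_1)^{1/2}\big)$$
has orthonormal columns in $V$ and satisfies $X^{\mathsf T}X''=C$. The tuples $(X,X')$ and $(X,X'')$ have the same Gram matrix and fewer than $k$ vectors. Hence some $h\in\mathrm{Stab}(W)$ maps $W'$ into $V$.

For a unit vector $\xi=\Pi_W\xi$, it follows that $\|\Pi_V\xi\|\ge\|\Pi_{hW'}\xi\|=\|\Pi_{W'}\xi\|$. Schur's lemma gives $\mathbb E\|\Pi_V\xi\|^2=\nu(t)/d$, and (2) follows.

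*Step 2: dimensions.* We use Gelbart's theorem [Gel74]. For $u<k/2$, we have $\nu(u)>0$ exactly when the highest weight of $\rho$ is a partition $\lambda$ with at most $u$ rows. In that case $\nu(u)$ is the dimension of the $GL(u)$ representation with highest weight $\lambda$, namely
$$\nu(u)=\prod_{(i,j)\in\lambda}\frac{u+j-i}{\mathrm{hook}(i,j)} .$$
So only partitions with at most $r_0$ rows contribute. For these, define
$$D_\lambda=\prod_{(i,j)\in\lambda}(1+k/j)=\prod_i\binom{k+\lambda_i}{\lambda_i}\ge k .$$
The representation $\rho$ occurs in $\bigotimes_i\mathrm{Sym}^{\lambda_i}\mathbb C^k$ [FH91, §§6.1, 19.5], so $d\le D_\lambda$. Also $d\ge\nu(\lceil k/3\rceil)$, which gives
$$\frac d{\nu(t)}\ge\prod_{(i,j)\in\lambda}\frac{k/3+j}{t+j}\ge\prod_{(i,j)\in\lambda}\Big(1+\frac k{8\max(t,j)}\Big)\ge D_\lambda^{\alpha/8}.$$
In the last step, a factor with $j\ge t$ is at least $(1+k/j)^{1/8}$ by Bernoulli's inequality. A factor with $j<t$ is at least $k^\alpha/300\ge(1+k)^{\alpha/8}$. With (2), we get $\|\Pi_{W'}\Pi_W\|\le D_\lambda^{-\alpha/32}$ for large $k$.

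*Step 3: summation.* Since the $\Pi_{W_a}$ are projectors,
$$\|\Pi_{W_m}\cdots\Pi_{W_1}\|\le D_\lambda^{-\alpha(m-1)/32}\le D_\lambda^{-4-\alpha m/64}.$$
Because $\binom{k+l}{l}\ge kl$ for $l\ge1$, we have $\sum_{\lambda\ne\emptyset}D_\lambda^{-2}\le(1+2/k^2)^k-1\le1$. The Fourier series therefore converges absolutely, and its nontrivial terms sum to at most
$$\sum_{\rho\text{ nontrivial}} d^2\,\|\Pi_{W_m}\cdots\Pi_{W_1}\|\le k^{-\alpha m/64}.\qquad\square$$

### 2.2 Flat schedules

Call a collection of unit vectors *regular* if the Gram matrix of any $r$ or fewer of them has its spectrum in $[1-\vartheta,1+\vartheta]$, where $\vartheta=k^{-\alpha/2}/2$. An event on the vectors is *admissible* if it holds whenever they are regular and is invariant under rotating all of them together. The law of $Z$ *restricted to* an event $\mathcal G$ is the measure $E\mapsto\Pr[Z\in E,\ \mathcal G]$.

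**Definition 2.3 (flatness).** A family $(P_Q)_{Q\in\Gamma}$ of measures indexed by a compact group is *$\varepsilon$-flat* if
$$(1-\varepsilon)\bar P\le P_Q\le(1+\varepsilon)\bar P\quad\text{for every }Q,\qquad\text{where }\bar P=\int P_Q\,dQ .$$

A schedule with a given set of *pinned* vertices is *$\varepsilon$-flat* if some admissible event $\mathcal G$ has the following property. Fix any vectors $w$ for the pinned vertices, draw the others independently and uniformly from the sphere, and use frames $(I,Q)$. Then the laws of the answers, restricted to $\mathcal G$, are $\varepsilon$-flat over $Q\in\mathrm{Stab}(w)$. By default no vertex is pinned.

Applying the same randomized map to every $P_Q$ preserves flatness. We also need three simple rules.

**Lemma 2.4.** Let $\varepsilon,\eta\le1/2$.

(a) An $\varepsilon$-flat family has $P_Q\approx_{2\varepsilon}\bar P$. Conversely, if every $P_Q\approx_\eta P$ for one measure $P$, then the family is $4\eta$-flat.

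(b) If $(P_Q)$ and $(P'_Q)$ are $\varepsilon$-flat, then $Q\mapsto\int P_U\otimes P'_{QU^{-1}}\,dU$ is $\varepsilon^2$-flat.

(c) If a schedule is $\varepsilon$-flat, then for any pinned vectors $w$ and frames $(R,R')$, its restricted law is $\approx_{2\varepsilon}$ a measure that depends only on $(Rw,R'w)$.

*Proof.* Part (a) follows from $1-\varepsilon\ge e^{-2\varepsilon}$ and $e^{2\eta}-1\le4\eta$.

In (b), the integral minus $\bar P\otimes\bar P'$ equals $\int(P_U-\bar P)\otimes(P'_{QU^{-1}}-\bar P')\,dU$. This lies between $\pm\varepsilon^2\bar P\otimes\bar P'$.

For (c), substituting $g\mapsto Rg$ gives pinned vectors $Rw$ and frames $(I,R'R^{-1})$. The rotations that take $Rw$ to $R'w$ form a coset $Q_0\,\mathrm{Stab}(Rw)$. Multiplying the right-hand answers by $Q_0$ preserves flatness, so the average over this coset is the required measure. $\square$

**Lemma 2.5 (chain lemma).** Let $w$ be a fixed tuple of unit vectors and put $\Gamma=\mathrm{Stab}(w)$. Let $X_1,\dots,X_m$ be disjoint tuples of independent uniform unit vectors, with $|w|+|X_a|+|X_{a+1}|\le r$ for all $a<m$. Put $R_0=I$ and $R_m=Q\in\Gamma$, and draw $R_1,\dots,R_{m-1}$ independently from Haar measure on $\Gamma$. Then the laws of the *chain data*
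$$\Delta=(R_{a-1}X_a,\ R_aX_a)_{a=1}^m,$$
restricted to an admissible event, are $\varepsilon_0$-flat over $Q\in\Gamma$.

*Proof.* Let $\mathcal A$ be the event that for every $a<m$, the projections of $\mathrm{span}\,X_a$ and $\mathrm{span}\,X_{a+1}$ onto $w^\perp$ have cosine at most $k^{-\alpha/2}$.

Suppose the vectors are regular. The joint Gram matrix of the two projected tuples is a Schur complement of a matrix with spectrum in $[1-\vartheta,1+\vartheta]$, so its spectrum lies in that interval too. The cosine is then at most $\vartheta/(1-\vartheta)\le k^{-\alpha/2}$. Thus $\mathcal A$ is admissible. It is also determined by $\Delta$, which contains $R_aX_a$ and $R_aX_{a+1}$.

First let $Q$ be Haar-random in $\Gamma$. Put $Y_a=R_{a-1}X_a$ and $U_a=R_aR_{a-1}^{-1}$. These are all independent, each $U_a$ is Haar, and $\Delta=(Y_a,U_aY_a)_a$. Given $\Delta$, we therefore have $U_a=U_a^0h_a$, where $U_a^0\in\Gamma$ is fixed and the $h_a\in\mathrm{Stab}(w,Y_a)$ are independent and Haar. Writing $O_a=U_a^0\cdots U_1^0$ and $O_0=I$,
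$$Q=U_m\cdots U_1=O_m\,h_m'\cdots h_1',\qquad h_a'=O_{a-1}^{-1}h_aO_{a-1}.$$

Let $W_a$ be the projection of $O_{a-1}^{-1}\,\mathrm{span}\,Y_a$ onto $w^\perp$. Then $h'_a$ is Haar in the stabilizer of $W_a$ inside $SO(w^\perp)$. The rotation $O_a$ maps $(W_a,W_{a+1})$ to the projected spans of $(R_aX_a,R_aX_{a+1})$. So on $\mathcal A$, Lemma 2.2 applies in dimension $\dim w^\perp\ge k/2$. It shows that the conditional density of $Q$ given $\Delta$ lies in $[1-\varepsilon_0,1+\varepsilon_0]$.

By Bayes' rule, the flatness inequalities hold for almost every $Q$. Replacing $Q$ by $OQ$ with $O\in\Gamma$ only multiplies the last entry $R_mX_m$ by $O$, and this operation preserves $\bar P$. Hence they hold for every $Q$. $\square$

### 2.3 Schedules of large width

**Proposition 2.6.** Let $p,B$ be positive integers with $2p(B+1)\le r$ and $256mB\varepsilon_0\le1$, and put $\varepsilon=(16mB)^{-2}$. Every schedule with width at most $p$, at least $(2m)^h$ layers and at most $B^h$ steps is $\varepsilon$-flat.

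*Proof.* In each cell of the given schedule, pin the vertices that are named both during the cell's steps and outside them. Each such vertex is active at the cell's first or last step, so there are at most $2p$ of them. We show by induction on $j$ that every cell with at least $(2m)^j$ layers and at most $B^j$ steps is $\varepsilon$-flat. The whole schedule has no pinned vertices, so the case $j=h$ proves the proposition.

For $j=0$ there is at most one query. Its answer involves $Q$ only if it is $Qg_u$. This equals $g_u$ if $u$ is pinned and is uniform otherwise, so the cell is $0$-flat.

For $j\ge1$, fix the pinned vectors $w$ and put $\Gamma=\mathrm{Stab}(w)$. Split the layers into two halves of $m$ *segments* each, every segment having at least $(2m)^{j-1}$ layers. Split the steps into at most $B$ *blocks* of length at most $B^{j-1}$.

*One half.* Run one half with frames $(I,Q)$, where $Q\in\Gamma$. Let $X_a$ be the vectors of the unpinned vertices of segment $a$ that are named in more than one block. Each of these vertices is active at the first step of some block, so $|X_a|\le pB$.

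Draw $R_0,\dots,R_m$ as in Lemma 2.5, and run each of the at most $mB$ subcells (segment $a$, one block) with frames $(R_{a-1},R_a)$. Their answers determine those of the half, because $\langle g_u,g_v\rangle=\langle R_ag_u,R_ag_v\rangle$ at the junction between segments $a$ and $a+1$.

The pinned vertices of a subcell in segment $a$ are exactly its vertices whose vectors belong to $w$ or $X_a$. Its other vertices occur in no other subcell. Given $w$, the $X_a$ and the frames, the subcells are therefore independent. By induction and Lemma 2.4(c), each restricted law is $\approx_{2\varepsilon}$ a measure that depends only on $w$ and $(R_{a-1}X_a,R_aX_a)$, hence only on $w$ and the chain data.

Restrict to the event of Lemma 2.5 and to the events of all subcells. Their intersection is admissible. The restricted law of the half is then $\approx_\eta$ a measure independent of $Q$, where
$$\eta=2mB\varepsilon+2\varepsilon_0\le4mB\varepsilon .$$
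By Lemma 2.4(a), these laws are $16mB\varepsilon=\sqrt\varepsilon$-flat over $\Gamma$.

*Both halves.* Draw $U\in\Gamma$ from Haar measure, and run the halves with frames $(I,U)$ and $(U,Q)$. Given $U$ they are independent, and their answers determine those of the cell. Since $U$ fixes $w$, the second half has the same restricted law as with frames $(I,QU^{-1})$. By Lemma 2.4(b), the cell is $\varepsilon$-flat. $\square$

### 2.4 Schedules of constant width

When the width is very small, we can induct on the width and allow far more steps.

**Proposition 2.7.** Suppose $2p\le r$ and $(24T)^p\varepsilon_0\le1/3$. Every schedule with width at most $p$, at least $(6mp)^p$ layers and at most $T$ steps is $1/3$-flat.

*Proof.* We show by induction on $j\le p$ that a schedule with width at most $j$, at least $(6mp)^j$ layers and at most $T$ steps is $\varepsilon_j$-flat, where $\varepsilon_j=(24T)^j\varepsilon_0$. For $j=0$ there are no queries. Let $j\ge1$, and delete the idle steps.

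*Phases.* Divide the steps greedily into *phases*. At the first step of a phase, choose an active vertex whose last query is latest. Call it the *spine*, and end the phase with that query. The spine is active throughout its phase, and no vertex active at the start of a phase is named after that phase.

Consequently each vertex is named either in a single phase or in exactly two consecutive phases. Let $X_i$ be the set of vertices named in both phases $i$ and $i+1$, with $X_0=\emptyset$. These sets are disjoint and have size at most $p$. Group the phases into *blocks* of $m$, adding empty phases at the end if needed. Block $\beta$ involves the sets $X_{(\beta-1)m},\dots,X_{\beta m}$.

*Cuts.* Split the layers into $6mp$ *bands* of at least $(6mp)^{j-1}$ layers each. Choose bands $J_0,J_1,\dots$ so that $J_\beta\ne J_{\beta-1}$, and so that $J_\beta$ contains no spine and no vertex of a set $X_i$ involved in block $\beta$ or $\beta+1$. This is possible because at most $2m+(2m+1)p+1<6mp$ bands are excluded.

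For each phase of block $\beta$, consider its two cells on the bands $J_{\beta-1}$ and $J_\beta$. Their vertices are named in no other phase. Their width is at most $j-1$, because the spine lies elsewhere. By induction they are $\varepsilon_{j-1}$-flat.

Run these cells with frames $(I,I)$, so that they report the true vectors at their outer junctions. Then replace each cell's restricted law by its average $\bar P$. There are at most $2T$ nonempty cells, so this changes the joint restricted law of all answers by a factor within $e^{\pm4T\varepsilon_{j-1}}$.

Each $\bar P$ is invariant under rotating the cell's right-hand reports, by Haar invariance. It is also invariant under rotating all reports together. So the two sides of a cell can now be rotated independently.

After the replacement, condition on the vectors of all the sets $X_i$. The phases are then independent. The restricted law of the answers in phase $i$ depends on $Q$ and on the vectors of $X_{i-1}\cup X_i$ only through

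1. $g_v$, for vertices to the left of both bands;
2. $Qg_v$, for vertices to the right of both bands;
3. the Gram matrix of the vertices between the bands.

Indeed, in the right or the middle region we may rotate the given vectors, the vertices named only in this phase, and the reports facing that region all together. The last two have invariant laws, and inner products do not change.

*The middle regions.* For $v\in X_{\beta m}$, reveal $g_v$ if $v$ lies to the left of $J_\beta$, and $Qg_v$ otherwise. For the other sets $X_i$, reveal the data in items 1 and 2. The law of everything revealed is independent of $Q$, and it includes items 1 and 2 for every phase.

In block $\beta$, let $X'_0,\dots,X'_m$ be the parts of its sets that lie between $J_{\beta-1}$ and $J_\beta$. If $J_{\beta-1}$ is to the right of $J_\beta$, we have revealed $X_0'$ in frame $I$ and $X'_m$ in frame $Q$. Otherwise the roles are reversed. The tuples $X'_1,\dots,X'_{m-1}$ are unrevealed and independent across blocks.

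Apply Lemma 2.5 to these $m+1$ tuples, in the appropriate order and with $w$ empty. The chain data determine the two revealed ends and all Gram matrices in item 3. The law of the two ends does not depend on $Q$. So, given the ends, the restricted law of item 3 in this block is almost surely $\approx_{2\varepsilon_0}$ a measure independent of $Q$.

There are at most $T$ blocks. Restricted to the intersection of all the events used, which is admissible, the law of the answers is thus $\approx_\eta$ a measure independent of $Q$, where
$$\eta=4T\varepsilon_{j-1}+2T\varepsilon_0\le6T\varepsilon_{j-1}.$$
Lemma 2.4(a) shows that the schedule is $24T\varepsilon_{j-1}$-flat. $\square$

### 2.5 From memory to width: Proof of Theorems 1.3 and 1.4

**Lemma 2.8.** There is an absolute constant $c_0>0$ with the following property. Let $T\ge2$ and $q=100LT^2$, and let $p$ be an integer. Suppose that
$$N\ge10^5LkT^3,\qquad r\ln(LT)\le c_0k^{1-\alpha},\qquad p\ge\frac{3\big(S+3\log n+\log(100T)\big)}{\log N}.$$
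Suppose also that every schedule with $L$ layers, $T$ steps and width at most $p$ is $1/3$-flat. Then no algorithm with $S$ bits and $c_0T/(k\log T)$ calls accepts the hard instances with probability at least $0.6$ when $s=1$ and at most $0.2$ when $s=-1$.

An algorithm for $\mathrm{Reg}$ gives such a test: accept when it outputs the marked column.

*Proof.* Suppose such an algorithm exists.

*Step 1: simulating the oracles.* We use three kinds of steps. A *draw* returns the label of a uniformly random vertex in a chosen layer. A *test* tells whether a label belongs to a vertex. A *query* is as in Definition 2.1 with frames $(I,Q_s)$. It takes labels, and returns an error if one of them does not belong to a vertex.

An entry or a norm of $A$ takes at most one test or query. The only norms that depend on the vectors are those of columns in layer $L$, whose squares are $(1+(g_u)_1^2)/q$. To sample a row by its norm, choose a layer or one of the other rows with known probabilities, and draw from the layer if one is chosen. To sample a column by its norm, sample a row and then an entry of that row.

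To sample within a row or column, first choose one of its at most two nonzero blocks, which takes at most one test or query. If that block ranges over a layer, its squared entries are proportional to $\langle g,g_v\rangle^2$ for some unit vector $g$, and these values average to $1/k$. Rejection sampling from draws then succeeds within $O(k\log T)$ steps, except with probability $1/(100T)$. Any other block can be read from one query.

Pad all simulated calls to the same length. The simulation has $T$ steps and fails with probability at most $0.01$. It stores two more indices and a few flags, so it uses at most $S'=S+3\log n$ bits.

*Step 2: fresh vertices.* Let $v_{a,t}$ be the vertex that a draw from layer $a$ would return at step $t$. Except with probability $LT^2/q=0.01$, the $T$ such vertices in each layer come from distinct bases. Conditioned on this, all $LT$ vectors are independent and uniform. Their labels are independent of the vectors, and are uniformly random and distinct within each layer.

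In the *ideal run*, step $t$ recognizes only the labels of the $v_{a,t'}$ with $t'<t$. The real run differs only if it mentions the label of some other vertex. Each of the at most $2T$ mentions in the ideal run does so with probability at most $qk/(N-T)$, for a total below $0.01$. So the ideal run accepts with probability at least $0.57$ if $s=1$, and at most $0.23$ if $s=-1$.

*Step 3: width.* The valid queries of an ideal run form a schedule on the vertices $v_{a,t}$, with all other steps idle. Fix a step $t$, and call $v_{a,t'}$ *old* if $t'<t$. Every vertex active at step $t$ is old and is mentioned at step $t$ or later.

Fix $s$, the seed, all vectors, all labels that are not old, and a state in $\{0,1\}^{S'}$. Run the algorithm from that state at step $t$. The old labels are still uniformly random, and the run learns about them only by mentioning labels. Each mention discovers a new old label with conditional probability at most $T/(N-3T)$. The probability of $p$ discoveries is therefore at most
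$$(2T)^p\Big(\frac T{N-3T}\Big)^p\le\Big(\frac{4T^2}N\Big)^p\le N^{-p/3}.$$
By a union bound over $t$ and the state, the width exceeds $p$ with probability at most $T2^{S'}N^{-p/3}\le0.01$.

*Step 4: regularity.* Write the vectors as normalized Gaussians. Apply (3) with $u^2=2r\ln(LT)+12$ to every set of at most $r$ of them, including single vectors. With probability at least $0.99$, all the corresponding Gram matrices have spectrum $1\pm O(\sqrt{r\ln(LT)/k})$. For small enough $c_0$, the vectors are then regular.

*Step 5: comparing the signs.* Fix the seed and the labels. There are finitely many possible schedules $H$. The run follows $H$ and accepts exactly when the answers to $H$ lie in some set $E_H$, which does not depend on $s$. Let $P^H_Q$ be the restricted laws from Definition 2.3. Flatness gives $P^H_{Q_1}\le2P^H_{Q_{-1}}$. Summing over schedules of width at most $p$,
$$\Pr_{s=1}[\text{accept, width}\le p,\text{ regular}]\le\sum_HP^H_{Q_1}(E_H)\le2\sum_HP^H_{Q_{-1}}(E_H)\le2\Pr_{s=-1}[\text{accept}].$$
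Averaging over the seed and labels gives $0.55\le0.46$, a contradiction. $\square$

*Proof of Theorem 1.3.* Take
$$\alpha=\tfrac12,\qquad p=\lceil4C\rceil+12,\qquad r=2p,\qquad k=\lceil\log^4n\rceil,\qquad m=\lceil\log n\rceil .$$
Let $L$ be the least odd integer above $(6mp)^p$. Put $N=\lfloor(n-1)/\ell\rfloor$ and $T=\lfloor(N/(10^5Lk))^{1/3}\rfloor=n^{1/3-o(1)}$. By (1), the instances belong to $\mathrm{Reg}(K,K)$ for some $K=(\log n)^{O(C)}$.

Since $\varepsilon_0=n^{-\Omega(\log\log n)}$, Proposition 2.7 applies for large $n$. The hypotheses of Lemma 2.8 also hold: $r\ln(LT)=O(\log n)=o(\sqrt k)$, and the required lower bound on $p$ is $3C+10+o(1)$. So the algorithm needs $n^{1/3-o(1)}\ge n^{0.3}$ calls. $\square$

*Proof of Theorem 1.4.* Here constants may depend on $\delta$. Take
$$\alpha=\delta/16,\qquad \ell=\lfloor\min(\kappa/9,K^{\delta/10})\rfloor,\qquad k=\lfloor K^2/(18\ell^3)\rfloor .$$
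By (1), the instances belong to $\mathrm{Reg}(K,\kappa)$. For large $\kappa_0$ we have $k\ge K^{2-0.3\delta}/20$, and hence $S\le K^{2-\delta}\le k^{1-4\alpha}$. Set
$$m=\lceil300/\alpha\rceil,\qquad B=\lceil k^\alpha\rceil,\qquad h=\lfloor\log_{2m}L\rfloor,\qquad T=B^h,$$
$$N=10^5LkT^3,\qquad n=\ell N+1,\qquad p=\lceil k^{1-4\alpha}\rceil,\qquad r=2p(B+1).$$

Then $\log n=O(\log^2k)$, $r=O(k^{1-3\alpha})$ and $\varepsilon_0\le(k/2)^{-4}$. So Proposition 2.6 and Lemma 2.8 both apply. Since $\kappa\le K$, we have $h=\Theta(\log\kappa)$, and therefore $T$ and $n$ are $K^{\Theta(\log\kappa)}$. For large $\kappa_0$, the bound $c_0T/(k\log T)$ is at least $K^{c\log\kappa}$. $\square$

## A Upper bounds

**Proof of Theorem 1.5.** Rescale so that $\|A\|=\|b\|=1$. Then $F=\|A\|_{\mathrm F}\le K$ and $\|x^*\|\ge1$. Ignore zero rows, on which $b$ vanishes. Let $a_i$ be row $i$ normalized to unit length, and let $\mu_i=\|A_{i,*}\|^2/F^2$. Fix a small absolute constant $\varepsilon$ and put $h=\lceil\log(\kappa^2\ln(1/\varepsilon))\rceil$. Define
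$$G_0=AA^{\mathsf T},\qquad G_{j+1}=2G_j-G_j^2,\qquad y_0=b,\qquad y_{j+1}=2y_j-G_jy_j .$$
Then $G_j=I-(I-AA^{\mathsf T})^{2^j}$, and $x=A^{\mathsf T}y_h=A^+G_hb$ satisfies $\|x-x^*\|\le\varepsilon\|x^*\|$.

*Part 1: entries of $G_j$.* Put $\gamma_j(i,i')=(G_j)_{i,i'}/\sqrt{\mu_i\mu_{i'}}$. Since $G_j=A\sum_{t<2^j}(I-A^{\mathsf T}A)^tA^{\mathsf T}$, we have $|\gamma_j|\le2^jF^2$. Also
$$\gamma_{j+1}(i,i')=2\gamma_j(i,i')-\mathbb E_{l\sim\mu}\big[\gamma_j(i,l)\,\gamma_j(l,i')\big].$$
We build unbiased estimators $\hat\gamma_j$ with second moment at most $V=2\cdot4^hF^4$.

For $j=0$, sample a column $c$ from row $i$ and return $F^2a_{i',c}/a_{i,c}$. For $j+1$, average $\lceil16+4V\rceil$ independent copies of
$$2\hat\gamma_j(i,i')-\hat\gamma_j(i,l)\,\hat\gamma_j(l,i'),$$
using fresh $l\sim\mu$ and independent recursive calls. Each copy has second moment at most $8V+2V^2$. So the average has variance at most $V/2$, and its squared mean is also at most $V/2$. Evaluated depth first, this takes $O(V)^h$ time and $O(h)$ words.

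*Part 2: an estimator of $x$.* Define
$$\hat\phi_0(i)=b_i/\sqrt{\mu_i},\qquad \hat\phi_{j+1}(i)=2\hat\phi_j(i)-\hat\gamma_j(i,l)\,\hat\phi_j(l),\quad l\sim\mu,$$
again with independent calls. Then $\mathbb E\,\hat\phi_j(i)=(y_j)_i/\sqrt{\mu_i}$. For $i\sim\mu$, the second moment starts at 1 and grows by a factor of at most $8+2V$ per level. Thus $\omega=F\hat\phi_h(i)$ satisfies
$$\mathbb E[\omega a_i]=x,\qquad \mathbb E\,\omega^2\le F^2(8+2V)^h .$$
Put $J=\lceil F^2(8+2V)^h/\varepsilon^2\rceil$. For independent pairs $(i_t,\omega_t)$, the vector $\hat x=\frac1J\sum_{t\le J}\omega_ta_{i_t}$ satisfies $\mathbb E\|\hat x-x^*\|^2\le2\varepsilon^2\|x^*\|^2$.

*Part 3: sampling without storing $\hat x$.* In one trial, generate the first pair and sample a column $c$ from row $i_1$. Then generate the other pairs one at a time, keeping only three running averages:
$$\hat x_c,\qquad \tau_c=\tfrac1J\sum_ta_{i_t,c}^2,\qquad \bar\omega=\tfrac1J\sum_t\omega_t^2 .$$
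If $\bar\omega\le J$, output $c$ with probability $\hat x_c^2/(J\tau_c)$, which is at most 1 by Cauchy–Schwarz. Otherwise the trial fails.

Let $z=\hat x\cdot\mathbf 1[\bar\omega\le J]$. The pairs are exchangeable, so the proposal probability $a_{i_1,c}^2$ may be replaced by its average $\tau_c$. Hence a trial outputs $c$ with probability $\mathbb E[z_c^2]/J$.

By Markov's inequality $\Pr[\bar\omega>J]\le\varepsilon^2$, so $\mathbb E\|z-x^*\|^2\le3\varepsilon^2\|x^*\|^2$. Therefore
$$\sum_c\big|\mathbb E z_c^2-(x_c^*)^2\big|\le\mathbb E\big[\|z-x^*\|\,\|z+x^*\|\big]=O(\varepsilon)\|x^*\|^2 .$$
A successful trial thus has total variation error $O(\varepsilon)$, and each trial succeeds with probability at least $1/(2J)$. Run at most $10J$ trials, which all fail with probability at most $e^{-5}$. Since $V=K^{O(1)}$ and $h=O(\log\kappa)$, the total time is $K^{O(\log\kappa)}$ and the memory is $O(\log\kappa)$ words. $\square$

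**Proof of Proposition 1.6.** The classical bounds are those of Lemma 2.8, with the parameters chosen in Section 2.5.

For the quantum algorithm, let $e$ be the indicator vector of the marked row. The marked column of $A$ is $e/\sqrt\ell$, and $A^+=A^{\mathsf T}(AA^{\mathsf T})^+$. So $e^{\mathsf T}(AA^{\mathsf T})^+b=\ell(1+s)$.

Discarding the column register of $|A\rangle$ leaves the state $\varrho=AA^{\mathsf T}/\|A\|_{\mathrm F}^2$, whose nonzero eigenvalues are at least $K^{-2}$. The number $e^{\mathsf T}\varrho^+b$ is zero if $s=-1$ and at least 2 if $s=1$. Put $\eta=K^{-3}/10$. Then
$$\int_0^\infty \exp(-\eta t)\sin(\varrho t)\,dt=\varrho(\varrho^2+\eta^2)^{-1},$$
which differs from $\varrho^+$ by at most $\eta^2K^6=0.01$ in norm. It therefore suffices to estimate the mean of $e^{\mathsf T}\sin(\varrho t)b$ to within $\eta/10$, where $t$ is exponentially distributed with rate $\eta$.

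This takes $\mathrm{poly}(K)$ Hadamard tests between the known states $e$ and $b/\sqrt2$, with $t$ truncated at $\mathrm{poly}(K)$. Controlled $\exp(-i\varrho t)$ can be implemented to error $\zeta$ from $O(1+t^2/\zeta)$ copies of $\varrho$, consumed one at a time [LMR14, KLL+17]. Taking $\zeta=\eta/100$ gives $\mathrm{poly}(K)$ copies and $O(\log n)$ qubits in total. $\square$
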